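\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mcl}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}
\newcommand{\perm}{{\boldsymbol{\pi}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Bx}{Box}

\title{Uniform meanders, uniform spanning trees,\\ and one-dimensional permuton limits}
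\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A uniform meander is conjectured to converge to a Liouville quantum gravity sphere decorated by two independent SLE$_8$ curves, and its permutation is conjectured to converge to the meandric permuton. We prove that every subsequential permuton limit of uniform meandric permutations has a closed support of finite length. In particular, every such limit is singular and its support has dimension one, as the conjecture predicts. This follows from a bound which is sharp at every scale: the plot of a uniform meandric permutation of size $2n$ meets $O(n/\ell)$ boxes of side $\ell$ in expectation.

The proof rests on an exact identity. After some local information is forgotten, either curve of a uniform meander is the Peano curve of a weighted uniform spanning tree on a random planar network. We also prove a crossing estimate for such curves which holds on arbitrary planar networks.
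\end{abstract}

\tableofcontents

\section{Introduction}

A \textbf{meander} of size $n$ is a pair of non-crossing perfect matchings of $\{1,\dots,2n\}$, drawn as arcs above and below the real line, whose union is a single loop. We call the loop the \textbf{road}, the circle $\mathbb R\cup\{\infty\}$ the \textbf{river}, the points $1,\dots,2n$ the \textbf{crossings}, and the crossing $1$ the \textbf{root}. Start the road at the root, along the lower arc. The \textbf{meandric permutation} $\sigma$ is defined by $\sigma(i)=j$ if $i$ is the $j$th crossing visited. Its \textbf{permuton} $\perm_\sigma$ is the probability measure on $[0,1]^2$ which is uniform on the union of the squares $[\frac{i-1}{2n},\frac{i}{2n}]\times[\frac{\sigma(i)-1}{2n},\frac{\sigma(i)}{2n}]$. Throughout, $\sigma_n$ is the permutation of a uniform meander of size $n$.

\medskip

Building on predictions of Di Francesco, Golinelli and Guitter~\cite{dgg}, Borga, Gwynne and Sun~\cite[Conjectures 1.4 and 1.8]{bgs} conjectured that a uniform meander converges to a Liouville quantum gravity (LQG) sphere of central charge $-4$ with two independent SLE$_8$ curves, and that $\perm_{\sigma_n}$ converges to the associated \emph{meandric permuton}. They proved that the closed support of this permuton has Hausdorff dimension one. Borga and Gwynne~\cite{bg} then showed that this support determines the surface and both curves. So permuton convergence would be a genuine form of convergence of meanders to SLE-decorated LQG. See~\cite{bfw} for a survey of permutons.

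These theorems concern the conjectured limit. For uniform meanders themselves, the rigorous results that we know in the literature are enumerative or local~\cite{ap,argunov}. The methods that work for meandric systems~\cite{bgp} or for tree-weighted maps~\cite{holden,hy} start from an encoding by a random walk, and the single-loop condition destroys this encoding. As far as we know, it was open whether $\perm_{\sigma_n}$ could converge to Lebesgue measure, that is, whether the two curves have any macroscopic relation at all.

The goal of this paper is to prove, for uniform meanders and with no unproved hypothesis, that every subsequential limit has the predicted dimension.

\subsection{Main result: uniform meandric permutations are one-dimensional}

For an integer $\ell\geq1$, let $\Bx_\ell(\sigma)$ be the number of boxes $(i\ell,(i+1)\ell]\times(j\ell,(j+1)\ell]$, with $i,j\in\mathbb Z$, which contain a point of the form $(x,\sigma(x))$. Every permutation of size $2n$ satisfies $\Bx_\ell(\sigma)\geq 2n/\ell$. For a uniform permutation, $\Bx_\ell$ is of order $\min\{n,(n/\ell)^2\}$.

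\begin{thm}\label{thm-box}
There is a constant $C$ such that for all $n\geq1$ and all $1\leq\ell\leq2n$,
\[
\E\left[\Bx_\ell(\sigma_n)\right]\leq C\,\frac n\ell .
\]
\end{thm}

In particular, for every $\ell$ and every $\delta>0$, with probability at least $1-C\delta$ a uniform crossing is within distance $\ell$ of at least $\delta\ell$ crossings along \emph{both} curves.

The space of permutons is compact, so $\perm_{\sigma_n}$ has subsequential limits in law. We write $\supp\perm$ for the closed support and $\mcl H^1$ for one-dimensional Hausdorff measure.

\begin{thm}\label{thm-permuton}
Let $\perm$ be any subsequential limit in law of $\perm_{\sigma_n}$. Then $\E[\mcl H^1(\supp\perm)]<\infty$, and almost surely the following hold.
\begin{enumerate}
\item The set $\supp\perm$ has Hausdorff and Minkowski dimension one. In particular, $\perm$ is singular with respect to Lebesgue measure.
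\item For Lebesgue-a.e.\ $t$, the lines $\{t\}\times[0,1]$ and $[0,1]\times\{t\}$ meet $\supp\perm$ in finitely many points.
\end{enumerate}
\end{thm}

The second assertion says that, in the limit, the time at which one curve visits a typical point determines the time at which the other curve visits it, up to finitely many choices.

\begin{remark}
We do not prove that the limit is unique, and we do not identify it. Our results also do not exclude degenerate one-dimensional limits, such as one supported on the diagonals. The conjectures of~\cite{bgs} remain open.
\end{remark}

\subsection{Proof strategy and intermediate results: spanning trees inside a meander}\label{sec-strategy}

A \textbf{diagram} $\mcl D$ is a finite connected graph embedded in the sphere whose vertices have degree four (\textbf{tiles}) or two (\textbf{crossings}). Color its faces black and white, so that the two sides of each edge have different colors. The \textbf{black graph} $G$ has the black faces as vertices, and one edge for each tile, joining the two black corners of that tile.

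Each tile can be smoothed in two ways, and we call it open if the smoothing joins its black corners. It is classical that the smoothed diagram is a single loop if and only if the open tiles form a spanning tree $T$ of $G$. The loop is then the \textbf{Peano curve} of $T$, and the closed tiles form a spanning tree of the white graph. Given conductances on the edges of $G$, the \textbf{weighted uniform spanning tree} (UST) has probability proportional to the product of the conductances of its edges.

\medskip
\noindent\underline{\emph{Step 1: The road is a Peano curve}.} Encode the two matchings by Dyck words. In Definition~\ref{def-select} we select a random set of peaks and valleys of these words, depending on a parameter $\ep\in(0,1/2]$. Each valley is selected with probability at least $1-2\ep$. Pinching the road at the selected places gives a diagram $\mcl D$. The \textbf{skeleton} is the planar map formed by $\mcl D$ and the rooted river.

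\begin{thm}\label{thm-ust}
Conditionally on the skeleton, the road of a uniform meander is the Peano curve of a weighted UST of the black graph of $\mcl D$, with conductances in $[\ep^2,\ep^{-2}]$.
\end{thm}

The UST Peano curve on $\mathbb Z^2$ converges to SLE$_8$~\cite{lsw}, and the conditioning above includes the river. So Theorem~\ref{thm-ust} gives a discrete reason to expect two independent SLE$_8$ curves.

The flip between a peak and a valley was used by Wei~\cite{wei} to define a dynamics on meandric systems. Local moves on meanders are studied in~\cite{ht}, and the description of a single meander by a tree appears for instance in~\cite{gnp}. We have not seen the conditional law in Theorem~\ref{thm-ust} before.

\medskip
\noindent\underline{\emph{Step 2: A crossing estimate on arbitrary networks}.} No random walk estimates are available on our black graph, so we need a bound which uses very little about it. Let $\Phi$ be a continuous function from the sphere to $[0,1]$. We call $\Phi$ \textbf{admissible} if $\{\Phi=\tau\}$ is connected for every $\tau\in[0,1)$. Its \textbf{energy} on $\mcl D$ is
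\begin{equation}\label{eq-K}
K(\Phi):=1+\sum_{F}\deg(F)\,\osc_{\ol F}(\Phi)^2 .
\end{equation}
Here the sum is over the faces of both colors, $\deg(F)$ is the number of corners of $F$ at tiles and crossings, and $\osc=\max-\min$. Let $N(\Phi)$ be the largest $m$ for which there are crossings $x_1,y_1,\dots,x_m,y_m$, in this cyclic order on the Peano curve, with $\Phi(x_i)=1$ and $\Phi(y_i)=0$.

\begin{thm}\label{thm-cross}
For $\lambda\in(0,1]$ and $p\geq1$ there is a constant $C=C(\lambda,p)$ such that the following is true. For every diagram, all conductances in $[\lambda,1/\lambda]$ and every admissible $\Phi$, the Peano curve of the weighted UST satisfies $\E[N(\Phi)^p]\leq CK(\Phi)^{6p}$.
\end{thm}

The proof, in Section~\ref{sec-cross}, follows Schramm's multiscale use of Wilson's algorithm~\cite{schramm}. A capacity increment argument replaces the Beurling estimate.

\medskip
\noindent\underline{\emph{Step 3: Test functions of bounded energy}.} We turn the skeleton into a square-tiled Riemann sphere. (Square-tiled surfaces were used for meanders, in a different regime, in~\cite{dgzz}.) We puncture this sphere at $k$ random crossings, and use its hyperbolic geometry to build $O(k)$ admissible functions (Section~\ref{sec-test}).

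The main work is to show that their energies are bounded on average (Section~\ref{sec-energy}). This requires that $\mcl D$ has no large faces near a point sampled from the \emph{hyperbolic area}, and that area depends on the whole meander. We use surgeries in the spirit of Kesten's pattern theorem~\cite{kesten}. A surgery on a bad region of size $t$ gains a factor exponential in $t$, and we show that it costs only a polynomial factor in area.

\medskip
\noindent\underline{\emph{Step 4: Both curves at once}.} Steps 1--3 show that the road is regular with respect to the test functions. We then resample the river, using Theorem~\ref{thm-ust} with the two curves exchanged. This keeps the road order, gives another uniform meander, and makes the new river regular with respect to the \emph{same} test functions. Theorem~\ref{thm-box} follows (Section~\ref{sec-final}).

\section{Meanders and their skeletons}\label{sec-skeleton}

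In this section we prove Theorem~\ref{thm-ust} and record how the skeleton depends on the meander. Throughout the paper, $C$ and $c$ are positive constants which may change from line to line and never depend on $n$, $k$ or $\ell$.

\subsection{Basic definitions and facts}

Let $\mcl M_n$ be the set of meanders of size $n$. We view $M\in\mcl M_n$ as a rooted $4$-regular planar map, with the point $\infty$ placed on the river just before the root. Exchanging the river and the road and reflecting the sphere is an involution of $\mcl M_n$. So each definition below has an \textbf{exchanged} version.

River edges and road edges alternate around each face $g$, and $\deg g$ is their total number. Two faces are \textbf{neighbors} if they share a crossing. For a set $S$ of faces, we put $\deg S=\sum_{g\in S}\deg g$, and we write $S^r$ for the set of faces within $r$ neighbor steps of $S$. The faces inside the road, joined across river edges, form a tree. So do the faces outside the road. We call these the \textbf{face trees}.

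The upper word $w\in\{U,D\}^{2n}$ has $w_j=U$ if $j$ is the left end of its upper arc. The position $j$, or the river edge $(j,j+1)$, is an upper \textbf{valley} if $w_jw_{j+1}=DU$. It is an upper \textbf{peak} if $w_jw_{j+1}=UD$ and the arc $(j,j+1)$ lies under another arc. A valley is \textbf{owned} by the face above it, and a peak by the face just above its arc. Lower peaks and valleys are defined by reflection. A face owns all of its river edges as valleys, except its leftmost and rightmost ones. For the two unbounded faces, the only exception is the edge through $\infty$.

Given a face $f$, and a road edge and a river edge on its boundary, we can push a small part of the road edge through $f$ and just across the river edge. We call this inserting a \textbf{finger} through $f$. The result is a meander with the same root and two more crossings. The face $f$ is cut into two \textbf{pieces}, and a face of degree two appears at the tip of the finger. The operation is the same in the exchanged picture. Fingers along disjoint paths can be inserted simultaneously. When an edge is used from both sides, we order the two fingers along it by a fixed convention.

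The next lemma follows from the ratio limit theorem in~\cite{argunov}. We include a short proof.

\begin{lem}\label{lem-ratio}
We have $|\mcl M_{n+1}|\leq C|\mcl M_n|$ for all $n$.
\end{lem}
\begin{proof}
Placing two meanders side by side and changing the lower letters $DU$ at the junction to $UD$ shows that $|\mcl M_n|$ is supermultiplicative. Hence there is $R\leq16$ with $|\mcl M_n|\leq R^n$ and $|\mcl M_n|=R^{n-o(n)}$.

A zigzag is a triple $i,i+1,i+2$ such that $(i,i+1)$ and $(i+1,i+2)$ are both arcs. A crossing can be expanded into a zigzag in two ways, and a zigzag can be contracted to a crossing. Let $j=\lceil\beta n\rceil$. If a meander has at most $j$ zigzags, then expanding $j$ of its crossings gives a meander with at most $6j$ zigzags. So the number of elements of $\mcl M_n$ with at most $j$ zigzags is at most $2^{6j}R^{n+j}/\binom{2n}{j}$. This is $o(|\mcl M_n|)$ if $\beta$ is small. Counting meanders with a marked zigzag now gives $\frac12\beta n|\mcl M_n|\leq4n|\mcl M_{n-1}|$ for large $n$.
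\end{proof}

\subsection{The road as the Peano curve of a spanning tree}

\begin{defn}\label{def-select}
Attach an independent \textbf{coin} to each side of each river edge. A coin is \textbf{rare} with probability $\ep$ and \textbf{common} otherwise. We write $\omega$ for the family of coins. On each side of the river, scan the positions $j=1,\dots,2n-1$ in order. If $j-1$ was selected, skip $j$. Otherwise, \textbf{select} $j$ if it is a valley with a common coin or a peak with a rare coin.
\end{defn}

The selected pairs of letters are disjoint. Replace each of them by a symbol $\ast$. The Dyck path has height at least one before each $\ast$. So giving each $\ast$ either of the \textbf{states} $UD$ and $DU$ produces two Dyck words, in which each $\ast$ is a peak or a valley.

To draw $\mcl D$, give every $\ast$ the state $UD$, and pinch each of the resulting small arcs to the innermost arc enclosing it. Each $\ast$ becomes a tile, and the two smoothings of the tile are the two states. The diagram is connected, because one of its smoothings is the road. The skeleton carries the same information as the two words in $U,D,\ast$.

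\begin{proof}[Proof of Theorem~\ref{thm-ust}]
Given a Dyck word $w$, the probability that the set of selected positions is $J$ equals
\[
\prod_{j\in J}p_j\prod_{j\notin J,\ j-1\notin J}(1-p_j),
\]
where $p_j=1-\ep$ at a valley, $p_j=\ep$ at a peak, and $p_j=0$ otherwise. Fix the skeleton. A factor in the first product depends only on the state of the $\ast$ at $j$. In the second product, the letter $w_j$ and the height before it are determined by the skeleton. So such a factor is constant unless $j+1\in J$, and in that case it depends only on the state of the $\ast$ at $j+1$.

Thus the joint law of the meander and the selection, given the skeleton, is proportional to a product over tiles of a weight in $[\ep^2,1]$ depending on the state of that tile. This product is restricted to the states which form a single loop, that is, to spanning trees. Take as conductance of a tile its open weight divided by its closed weight.
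\end{proof}

We will use two more properties of Definition~\ref{def-select}.
\begin{enumerate}[(S1)]
\item If two consecutive positions on one side are both peaks or valleys, then they have the same owner. Hence the tiles owned by a face are determined by the arrangement of the peaks and valleys which it owns, and by their coins.
\item If a valley $j$ is not selected, then the coin at $j$ or the coin at $j-1$ on the same side is rare. These two coins only affect tiles of the owner of the valley. Different valleys give disjoint pairs of coins.
\end{enumerate}

\subsection{The skeleton surface}\label{sec-surface}

The skeleton is a $4$-regular planar map, whose vertices are the tiles and the crossings. Take one unit square for each vertex, and glue the squares according to the edges. This gives a Riemann sphere $\Sigma$, which is determined by the skeleton. We draw the skeleton on $\Sigma$ by joining the center of each square to the midpoints of its sides. The closed faces of the skeleton are called \textbf{cells}. A cell $\mathsf c$ with $d_{\mathsf c}$ corners is a union of $d_{\mathsf c}$ quarter squares around a cone point.

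Smoothing the tiles merges the cells into the faces of $M$. For a set $S$ of faces, let $R(S)$ be the union of their cells. It is connected if $S$ is connected. A face $g$ owns at most $\deg g$ tiles, and the four corners of a tile lie in its owner or in neighbors of its owner. Therefore
\begin{equation}\label{eq-corners}
\sum_{\mathsf c\subset R(S)}d_{\mathsf c}\leq5\deg S^1 .
\end{equation}

Let $\mcl D'$ be the exchanged diagram, built from an independent family of coins $\omega'$. To draw $\mcl D'$ on $\Sigma$, first draw $M$ by smoothing the tiles of $\mcl D$ in very small neighborhoods. Then pinch the river along disjoint paths in the faces which own the tiles of $\mcl D'$. The crossings stay where they are.

\begin{defn}
A \textbf{chain} is a component of the face trees after deleting every edge which is a valley on at least one side. A \textbf{block} is a component of the face trees after deleting every edge which is a \emph{selected} valley on at least one side.
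\end{defn}

Each chain is a path, since a face has at most two river edges which are not its valleys. A block is a union of chains joined by unselected valleys. This is why we select almost all valleys: blocks can branch only at rare coins.

\begin{lem}\label{lem-blocks}
Each face $F$ of $\mcl D$ can be assigned to a block $B$ so that $F\subset R(B^2)$, and so that the faces assigned to $B$ have total degree at most $5\deg B^2$. The same holds for $\mcl D'$ and the exchanged blocks, with $R(B^2)$ replaced by an arbitrarily small neighborhood of it.
\end{lem}
\begin{proof}
The face $F$ is a union of cells glued across river edges. The cell between a selected valley and its tile is a triangle with only one river edge. Remove these triangles from $F$. The remaining cells are connected across edges which are not selected valleys, so they lie in a single block $B$. If no cell remains, let $B$ be the block of one of the triangles. In both cases $F\subset R(B^1)$, and~\eqref{eq-corners} bounds the degrees.

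The same argument applies to $\mcl D'$. In our drawing, pinching can extend an exchanged cell only into a neighboring face, which accounts for $B^2$.
\end{proof}

Let $H$ be a connected set of faces. We say that $(\wt M,\wt\omega)$ is a \textbf{modification} of $(M,\omega)$ in $H$ in either of two cases:
\begin{itemize}
\item $\wt M$ is obtained by inserting $j\leq\deg H$ fingers through faces of $H$, and $\wt\omega=\omega$ on the river edges which are not subdivided;
\item $\wt M=M$, and $\wt\omega$ differs from $\omega$ only at coins which cannot affect tiles owned by faces outside $H$.
\end{itemize}
The faces outside $H^2$ are then also faces of $\wt M$. We write $\wt S$ for the set of all other faces of $\wt M$, and $\wt\Sigma$ for the new surface.

\begin{lem}\label{lem-modif}
For a modification in $H$, the sets $R(H^2)$ and $R(\wt S)$ are connected, and their cells have at most $C\deg H^3$ corners in total. There is a conformal bijection $\wt\Sigma\setminus R(\wt S)\to\Sigma\setminus R(H^2)$ which sends each crossing to itself.
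\end{lem}
\begin{proof}
Each finger adds $8$ to the total degree, so the first claim follows from~\eqref{eq-corners}.

Let $g\notin H^1$. Every subdivided edge borders a face of $H$. So no edge with an endpoint on the boundary of $g$ is subdivided. This covers the edges of $g$ and the river edges under its peaks. The root is unchanged, so $g$ owns the same peaks and valleys, with the same coins. By (S1) it owns the same tiles.

The cells of a face are determined by its boundary, its own tiles, and the tiles of its neighbors. So the cells of the faces outside $H^2$, and the gluings among them, are unchanged. This gives an isometry between the two complements.
\end{proof}

\section{A crossing estimate for spanning trees on arbitrary planar networks}\label{sec-cross}

In this section we prove Theorem~\ref{thm-cross}. Constants may depend on $\lambda$ and $p$. We write $K=K(\Phi)$ and $\osc(F)=\osc_{\ol F}(\Phi)$, and we let $\mcl E$ be the Dirichlet form of the weighted black graph $G$.

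\subsection{Preliminary lemmas}

Call a face \textbf{exterior} if its closure meets $\{\Phi=0\}$. We may assume that $\Phi$ vanishes at some crossing, so that there are exterior faces of both colors. Delete the exterior vertices from the tree $T$. Let $N_{\mathrm b}$ be the number of remaining components which contain a face whose closure meets $\{\Phi=1\}$. Define $N_{\mathrm w}$ in the same way from the white tree.

\begin{lem}\label{lem-jordan}
We have $N(\Phi)\leq K+N_{\mathrm b}N_{\mathrm w}$.
\end{lem}
\begin{proof}
Take $x_1,y_1,\dots,x_m,y_m$ as in the definition of $N(\Phi)$. An exterior face incident to some $x_i$ has oscillation one. So at most $K$ of the $x_i$ are incident to an exterior face. Each remaining $x_i$ determines a black component and a white component.

Suppose that $x_i\neq x_j$ determine the same two components. Join them by a simple path through the faces and open tiles of the black component, and by a simple path through the faces and closed tiles of the white component. The union is a Jordan curve in $\{\Phi>0\}$, which crosses the Peano curve at $x_i$ and $x_j$ and meets it nowhere else. So it separates two of the points $y_1,\dots,y_m$. This is impossible, since $\{\Phi=0\}$ is connected.
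\end{proof}

\begin{lem}\label{lem-coarea}
Let $\gamma,\gamma'$ be sets of black faces and let $I\subset(0,1)$ be an interval. Assume that $\Phi$ takes each value in $I$ on the closure of a face of $\gamma$, and also on the closure of a face of $\gamma'$. If $u\geq1/8$ on $\gamma$ and $u=0$ on $\gamma'$, then $\mcl E(u)\geq c|I|^2/K$.
\end{lem}
\begin{proof}
Each white face $W$ is surrounded by a closed walk $\partial W$ in $G$ of length at most $\deg W$. Fix $\tau\in I$. Consider the black faces whose closures meet $\{\Phi=\tau\}$, together with the walks $\partial W$ of the white faces whose closures meet $\{\Phi=\tau\}$. The faces containing any one point of the level set give a connected part of this subgraph. Since the level set is connected, so is the whole subgraph. It meets $\gamma$ and $\gamma'$, so
\[
\frac18\leq\sum_{W:\,\tau\in\Phi(\ol W)}\ \sum_{e\in\partial W}|\nabla u(e)| .
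\]
Integrating over $\tau\in I$ and applying Cauchy--Schwarz gives
\[
\frac{|I|}8\leq\sum_W\osc(W)\sum_{e\in\partial W}|\nabla u(e)|\leq C\sqrt{K\,\mcl E(u)} .\qedhere
\]
\end{proof}

We use two standard facts; see~\cite[Chapters 4 and 10]{lp}.
\begin{itemize}
\item The weighted UST of a network stochastically dominates the weighted UST of the network obtained by identifying a set of vertices~\cite{fm}. Adding edges cannot increase $N_{\mathrm b}$. So, to bound $N_{\mathrm b}$, we may identify all exterior vertices.
\item The resulting tree is generated by Wilson's algorithm~\cite{wilson}. Start from the forest consisting of the exterior vertices. Repeatedly run a random walk until it hits the current forest, and add its loop erasure. The starting vertices may be chosen adaptively.
\end{itemize}
Below, a ``walk'' is always stopped on hitting the current forest. For a black face $v$, put $f(v)=\min_{\ol v}\Phi$. Adjacent black faces share a point, so $f(v)-f(v')\leq\osc(v')$ whenever $v\sim v'$. In particular, $\mcl E(f)\leq CK$.

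\begin{lem}\label{lem-stage}
Let $a\in[1/4,1/2]$ and $w\in(0,1/100]$. From any state of Wilson's algorithm, we can run $\nu$ more walks, all started in $\{f\geq a-3w\}$, so that the following hold.
\begin{enumerate}
\item For every $q\geq1$ we have $\|\nu\|_q\leq C_qK^2w^{-5}$.
\item Afterwards, for every $i\geq0$, a walk started in $\{f\geq a+9iw\}$ ends at an exterior vertex with probability at most $3^{-i}$.
\end{enumerate}
\end{lem}
\begin{proof}
First run walks from all vertices in $\{f\geq a-3w\}$ which have a neighbor of oscillation larger than $w$. There are at most $K/w^2$ of them. From now on, a step from a vertex of $\{f\geq a-3w\}$ outside the forest decreases $f$ by at most $w$.

For $y\in w\mathbb Z$, let $Z_y=\{|f-y|\geq3w\}$, and let $h_y(v)$ be the probability that a walk from $v$ ends in $Z_y$. This function changes as the forest grows. Let $y(v)$ be a point of $w\mathbb Z$ nearest to $f(v)$. As long as there is a vertex $v$ with $f(v)\geq a$ and $h_{y(v)}(v)\geq1/4$, run a walk from it.

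\medskip
\noindent\underline{Step 1: The number of walks.} Consider such a walk, with $y=y(v)$. Call it successful if it ends in $Z_y$ and never visits $\{h_y<1/8\}$. By the strong Markov property, it is successful with conditional probability at least $1/4-1/8$. So for the first assertion it suffices to show that there are at most $CK^2w^{-5}$ successes.

For a success, let $\gamma$ be the part of the new branch before it first leaves $\{|f-y|\leq2w\}$. The next vertex has oscillation at most $w$. Hence the values of $\Phi$ on the closed faces of $\gamma$ cover one of the two intervals $[y+w/2,y+w]$ and $[y-w,y-w/2]$. Fix $y$ and one of the two intervals. Let $\gamma_1,\gamma_2,\dots$ be the corresponding paths, in the order in which they were created.

Let $u_i(x)$ be the probability that the unstopped random walk on $G$ from $x$ hits $\gamma_1\cup\dots\cup\gamma_i$ before $Z_y$. The Dirichlet principle gives
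\[
\mcl E(u_i)\leq\mcl E(f)/w^2\leq CK/w^2 .
\]
When $\gamma_{i+1}$ is created, the forest already contains $\gamma_1,\dots,\gamma_i$. So $1-u_i\geq h_y\geq1/8$ on $\gamma_{i+1}$. Thus $u_{i+1}-u_i$ is at least $1/8$ on $\gamma_{i+1}$, and it vanishes on $Z_y\cup\gamma_1\cup\dots\cup\gamma_i$. The function $u_i$ is harmonic off the latter set, so by Lemma~\ref{lem-coarea},
\[
\mcl E(u_{i+1})-\mcl E(u_i)=\mcl E(u_{i+1}-u_i)\geq cw^2/K .
\]
So there are at most $CK^2w^{-4}$ paths $\gamma_i$. There are at most $C/w$ values of $y$, which proves the first assertion.

\medskip
\noindent\underline{Step 2: The escape probability.} When we stop, a walk from any $v$ with $f(v)\geq a$ ends in $\{|f-f(v)|<4w\}$ with probability at least $3/4$. Suppose that $f(v)\geq a+9w$, and let $q$ be the probability that the walk from $v$ visits $\{f\leq f(v)-8w\}$. The first such vertex $v'$ has $f(v')\geq f(v)-9w\geq a$. From $v'$, the walk ends in $\{f<f(v)-4w\}$ with probability at least $3/4$. Hence $\frac34q\leq\frac14$. Exterior vertices have $f=0$, so iterating the bound $q\leq1/3$ proves the second assertion.
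\end{proof}

\subsection{Proof of Theorem~\ref{thm-cross}}

\begin{proof}[Proof of Theorem~\ref{thm-cross}]
Apply Lemma~\ref{lem-stage} successively for $j=1,2,\dots$, with
\[
a_j=\tfrac12-2^{-j-1}\quad\text{and}\quad w_j=4^{-j}/100 .
\]
Let $\nu_j$ be the number of walks in stage $j$, and let $E_j$ be the event that one of them ends at an exterior vertex. The probability of ending at an exterior vertex can only decrease as the forest grows. Since $a_{j+1}-3w_{j+1}\geq a_j+9\cdot2^jw_j$, we get $\PP(E_{j+1})\leq3^{-2^j}\E[\nu_{j+1}]$.

After stage $j$, the same bound $3^{-2^j}$ applies to walks started in $\{f\geq1/2\}$. There are only finitely many forests, so for large $j$ such walks cannot end at an exterior vertex at all. They then create no new component. A face with $f<1/2$ whose closure meets $\{\Phi=1\}$ has oscillation at least $1/2$, and there are at most $4K$ such faces. Therefore
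\[
N_{\mathrm b}\leq4K+\nu_1+\sum_{j\geq2}\nu_j\mathbf 1_{E_j}.
\]
By Cauchy--Schwarz,
\[
\|\nu_j\mathbf 1_{E_j}\|_{2p}\leq\|\nu_j\|_{4p}\,\PP(E_j)^{1/(4p)}\leq CK^3w_j^{-8}\,3^{-2^{j-1}/(4p)} .
\]
This is summable, so $\|N_{\mathrm b}\|_{2p}\leq CK^3$. The white tree is a weighted UST with the reciprocal conductances, so the same bound holds for $N_{\mathrm w}$. Lemma~\ref{lem-jordan} concludes the proof.
\end{proof}

\section{Test functions on the punctured skeleton surface}\label{sec-test}

This section is deterministic. Let $Y$ be a set of $k+1\geq3$ crossings, which we call \textbf{marks}. Give $\Sigma\setminus Y$ its complete hyperbolic metric, which has area $2\pi(k-1)$. Distances, balls and areas refer to this metric. The injectivity radius $\inj$ is $1$-Lipschitz, and we set $\inj=0$ on $Y$.

\subsection{Construction of the test functions}

We use the collar theorem~\cite[Chapter 4]{buser} in the following form. There is an absolute constant $\eta>0$ such that for $r\leq\eta$ the set $\{\inj<r\}$ has at most $2k$ components. Each one is an annulus around a closed geodesic or a disk around a single mark. The components lie in disjoint standard collars, which extend at least unit distance beyond them. Each boundary circle of a component has length at most $Cr$. On its outer side, it borders an annulus in the collar of modulus at least $c/r$.

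\begin{lem}\label{lem-test}
There is a family $\mcl F$ of at most $Ck$ admissible functions, determined by $(\Sigma,Y)$, with the following properties.
\begin{enumerate}
\item Each $\Phi\in\mcl F$ is $C$-Lipschitz. It is locally constant outside a closed set $V_\Phi\subset\{\inj\geq\eta/2\}$ of diameter at most $C$. A set of bounded diameter meets a bounded number of the sets $V_\Phi$.
\item The surface $\Sigma\setminus Y$ is covered by \textbf{patches}. For each patch there are $\Phi_1,\Phi_2\in\mcl F$, possibly equal, which equal one on the patch, and such that all marks but at most one lie in $\{\Phi_1=0\}\cup\{\Phi_2=0\}$. Each function is used for one patch.
\end{enumerate}
\end{lem}
\begin{proof}
Take a maximal $\eta/10$-separated subset of $\{\inj\geq\eta\}$. By area it has at most $Ck$ points. For each such point $z$, the ball $\ol B(z,\eta/10)$ is a patch. Its function decreases linearly in the distance to $z$, from one on the patch to zero outside $B(z,\eta/5)$.

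Each component of $\{\inj<\eta\}$ is also a patch, with one function for each of its boundary circles. This function equals one on the side of the circle which contains the patch. On the other side it decreases linearly to zero over distance $\eta/10$.

Each $V_\Phi$ is near a disk of area at least $c$, and these disks can be chosen with bounded overlap. This gives the last claim in the first assertion. The other claims are immediate.
\end{proof}

For a cell $\mathsf c$, glue $d_{\mathsf c}$ abstract unit squares cyclically around a vertex, and consider the flat disk of radius $9/10$ around that vertex. This disk maps holomorphically to $\Sigma$, and the image of the concentric disk of radius $3/4$ contains $\mathsf c$. For $U\subset\Sigma$, let $a(\mathsf c;U)$ be the area of the preimage of $U$ in the pulled-back hyperbolic metric. Put $a(\mathsf c)=a(\mathsf c;\Sigma)$. Then
\begin{equation}\label{eq-area}
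\sum_{\mathsf c}a(\mathsf c;U)\leq4\operatorname{Area}(U)\qquad\text{and}\qquad a(\mathsf c)\leq Cd_{\mathsf c}.
\end{equation}
The first bound holds because a square has four corners. The second follows from the Schwarz--Pick lemma, since marks occur only at centers of squares. Indeed, the disk of flat radius $1/4$ has area $O(d_{\mathsf c})$ in the hyperbolic metric of the disk of flat radius $1/2$. The rest is covered by $O(d_{\mathsf c})$ small flat disks whose doubles contain no mark except possibly at the center, and each of these has bounded area.

\begin{lem}\label{lem-length}
Let $r\leq\eta$, let $z\in\mathsf c$ satisfy $\inj(z)\geq r$, and put $\Delta=C_*\sqrt{d_{\mathsf c}\,a(\mathsf c;B(z,r))}$ for a large absolute constant $C_*$. If $\Delta\leq r/10$, then $\mathsf c\subset\ol B(z,2\Delta)$.
\end{lem}
\begin{proof}
This is the classical length--area argument. By Cauchy--Schwarz, some flat circle of radius in $(3/4,9/10)$ has an image $\gamma$ whose length inside $B(z,r)$ is at most $\Delta$. Let $\Omega$ be the image of the open disk which the circle bounds. Then $\mathsf c\subset\Omega$ and $\partial\Omega\subset\gamma$.

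The set $\Omega\cap B(z,r)$ has area less than $\Delta^2$. So $\Omega$ does not contain $B(z,\Delta)$, and $\gamma$ meets this ball. By the length bound, $\gamma\subset\ol B(z,2\Delta)$. The complement of $\ol B(z,2\Delta)$ is connected and misses $\partial\Omega$. By the area bound it is not contained in $\Omega$, so it is disjoint from $\Omega$.
\end{proof}

Let $V_\Phi^+$ be the $\eta$-neighborhood of $V_\Phi$. If $\mathsf c$ misses $V_\Phi$, then $\Phi$ is constant on $\mathsf c$. Otherwise, we apply Lemma~\ref{lem-length} at a point of $\mathsf c\cap V_\Phi$ with $r=\eta/2$, or the bound $\osc\leq1$ when $\Delta>r/10$. In all cases,
\begin{equation}\label{eq-cell}
\osc_{\mathsf c}(\Phi)^2\leq Cd_{\mathsf c}\,a(\mathsf c;V_\Phi^+).
\end{equation}
Let $R$ be a connected union of cells with at most $s$ corners in total. Summing oscillations over the cells and using Cauchy--Schwarz, we get
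\begin{equation}\label{eq-region}
\osc_R(\Phi)^2\leq Cs\sum_{\mathsf c\subset R}a(\mathsf c;V_\Phi^+).
\end{equation}
We put
\[
\Osc(R):=\sum_{\Phi\in\mcl F}\osc_R(\Phi)^2\qquad\text{and}\qquad a(R):=\sum_{\mathsf c\subset R}a(\mathsf c).
\]
By~\eqref{eq-region}, bounded overlap and~\eqref{eq-area}, we have $\Osc(R)\leq Cs\,a(R)\leq Cs^2$.

\subsection{Stability under local modifications}

The next proposition bounds oscillations on one surface by area on another. It is what allows us to perform surgeries under the hyperbolic area measure.

\begin{prop}\label{prop-stable}
Let $(\Sigma,Y)$ and $(\wt\Sigma,\wt Y)$ be skeleton surfaces with the same number of marks. Let $R\subset\Sigma$ and $\wt R\subset\wt\Sigma$ be connected unions of cells, each with at most $s$ corners in total. Assume that there is a conformal bijection $\psi:\wt\Sigma\setminus\wt R\to\Sigma\setminus R$ which maps $\wt Y\setminus\wt R$ onto $Y\setminus R$. Then
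\[
\Osc(R)\leq Cs^3a(\wt R).
\]
\end{prop}
\begin{proof}
We use two standard consequences of Gr\"otzsch's theorem~\cite[Chapter 4]{ahlfors}.
\begin{enumerate}[(G1)]
\item If a set in a Jordan domain $U$ is separated from $\partial U$ by an annulus of modulus $m\geq1/10$, then its diameter in the hyperbolic metric of $U$ is at most $Ce^{-2\pi m}$.
\item If a point of an annulus $U$ is separated from each end of $U$ by an essential annulus of large modulus $m$, then it lies on an essential loop of length at most $C/m$ in the hyperbolic metric of $U$. At a puncture the condition is automatic.
\end{enumerate}
Let $r\leq\eta/2$ be a small absolute constant, to be chosen below. Put
\[
\Delta=4C_*\sum_{\mathsf c\subset\wt R}\sqrt{d_{\mathsf c}\,a(\mathsf c)}\leq C\sqrt{s\,a(\wt R)} .
\]
If $\Delta>r/10$, then $a(\wt R)\geq c/s$, and the claim follows from $\Osc(R)\leq Cs^2$. So assume that $\Delta\leq r/10$.

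\medskip
\noindent\underline{Case 1: Some $z\in\wt R$ has $\inj(z)\geq2r$.} Applying Lemma~\ref{lem-length} along sequences of distinct touching cells, starting from $z$, gives $\wt R\subset\ol B(z,\Delta)$. The ball $B(z,r)$ is an embedded disk with no marks. Hence
\[
U:=\Sigma\setminus\psi\bigl(\wt\Sigma\setminus B(z,r)\bigr)
\]
is a Jordan domain with no marks. In it, $R$ is separated from $\partial U$ by the annulus $\psi(B(z,r)\setminus\ol B(z,\Delta))$. By (G1) and the Schwarz--Pick lemma, $R$ has diameter at most $C\Delta/r$ in $\Sigma\setminus Y$. Lemma~\ref{lem-test} then gives $\Osc(R)\leq C\Delta^2/r^2\leq Cs\,a(\wt R)$.

\medskip
\noindent\underline{Case 2: $\wt R\subset\{\inj<2r\}$.} Then $\wt R$ lies in one component of this set. The complement of the component consists either of two closed disks which together contain all the marks, or of one closed disk which contains all the marks but one. Each disk contains marks. Along its boundary it also contains an annulus with no marks, of modulus at least $c/r$.

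The images of these disks under $\psi$ have the same properties and are disjoint from $R$. By (G2) and the Schwarz--Pick lemma, $\inj\leq Cr$ on $R$. Choose $r$ so that $Cr<\eta/2$. Then $R$ misses every $V_\Phi$, so $\Osc(R)=0$.
\end{proof}

\section{The energies of the test functions are bounded on average}\label{sec-energy}

Fix $2\leq k\leq n$. Let $M$ be uniform in $\mcl M_n$, with independent coins $\omega$ and $\omega'$. Let $Y$ consist of the root and an independent uniform set of $k$ other crossings. Let $\mcl F$ be the family from Lemma~\ref{lem-test}. We write $K(\Phi)$ and $K'(\Phi)$ for the energies~\eqref{eq-K} on $\mcl D$ and $\mcl D'$, both drawn on $\Sigma$ as in Section~\ref{sec-surface}. The goal of this section is the following estimate.

\begin{prop}\label{prop-energy}
If $\ep$ is a small enough absolute constant, then
\[
\E\Bigl[\sum_{\Phi\in\mcl F}\bigl(K(\Phi)^{12}+K'(\Phi)^{12}\bigr)\Bigr]\leq Ck .
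\]
\end{prop}

\subsection{Reduction to a tail bound for blocks}

We will choose absolute constants $L$ (a large integer), $\theta$, $\delta$ and $\ep$ (all small), in this order. Put $A=64L/\delta$.

The \textbf{hull} $H=H(B)$ of a connected set of faces $B$ is built as follows. Start with $H=B$. While $H^4\setminus H$ contains a face of degree larger than $A$, add this face together with a shortest path to it, using a fixed rule which does not look at the coins. Put $t=t(B)=\deg H$. Each step adds at most four faces, and at the end all faces of $H^4\setminus H$ have degree at most $A$. Hence
\begin{equation}\label{eq-hull}
|H\setminus B|\leq4t/A\qquad\text{and}\qquad\deg H^4\leq Ct .
\end{equation}

\begin{prop}\label{prop-tail}
The constants can be chosen so that for all $t$,
\[
\E\Bigl[\sum_{B:\,t(B)=t}\Osc\bigl(R(H(B)^2)\bigr)\Bigr]\leq Ce^{-ct}k ,
\]
where the sum is either over blocks or over exchanged blocks.
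\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop-energy} assuming Proposition~\ref{prop-tail}]
Fix $\Phi\in\mcl F$ and put $o_B=\osc_{R(B^2)}(\Phi)^2$. By Lemma~\ref{lem-blocks},
\[
K(\Phi)\leq C+C\sum_Bt(B)\,o_B .
\]
Let $g$ be a face. At most $|\{g\}^2|$ blocks $B$ satisfy $g\in B^2$, and each of them has $|\{g\}^2|\leq|B^4|\leq Ct(B)$. So $\sum_{B:\,g\in B^2}t(B)^{-1}\leq C$. Together with~\eqref{eq-corners}, \eqref{eq-region} and~\eqref{eq-area}, this gives the deterministic bound
\[
\sum_Bt(B)^{-2}o_B\leq C\sum_{\mathsf c}a(\mathsf c;V_\Phi^+)\leq C .
\]
H\"older's inequality now yields $K(\Phi)^{12}\leq C+C\sum_Bt(B)^{34}o_B$. Sum over $\Phi$, use $B\subset H(B)$, and apply Proposition~\ref{prop-tail}.

The proof for $K'$ is the same, with exchanged blocks. We take the neighborhoods in Lemma~\ref{lem-blocks} so small that they change each energy by at most one.
\end{proof}

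\subsection{A counting lemma}

Consider a class $\mcl T$ of pairs $(M,X)$, where $M\in\mcl M_n$ and $X$ is a set of faces. Assume that each pair comes with a connected set of faces $H$ such that $\deg H=t$ and $\deg H^4\leq Ct$. Assume also that each pair comes with at least $n_+$ ways of inserting $j\leq t$ fingers through faces of $H$.

\begin{lem}\label{lem-count}
Suppose that for each $\wt M\in\mcl M_{n+j}$ and each face $g$ of $\wt M$, at most $n_-$ choices of a pair and an insertion produce $\wt M$ with $g\in\wt S$. Then
\[
\E\Bigl[\sum_{X:\,(M,X)\in\mcl T}\Osc\bigl(R(H^2)\bigr)\Bigr]\leq Ct^3\,C_0^j\,\frac{n_-}{n_+}\,k ,
\]
where $C_0$ is an absolute constant which does not depend on $L,\theta,\delta,\ep$.
\end{lem}
\begin{proof}
Fix a pair, an insertion and $Y$. Keep the marks, and give fresh coins to the subdivided edges, so that $\wt\omega$ has the law of the coins of $\wt M$. By Lemma~\ref{lem-modif} and Proposition~\ref{prop-stable},
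\[
\E_\omega\bigl[\Osc(R(H^2))\bigr]\leq Ct^3\sum_{g\in\wt S}\E_{\wt\omega}\bigl[a(R(g))\bigr],
\]
where the right side is computed on $(\wt\Sigma,Y)$. The probability of $(M,Y)$ at size $n$, divided by the probability of $(\wt M,Y)$ at size $n+j$, is
\[
\frac{|\mcl M_{n+j}|}{|\mcl M_n|}\binom{2n+2j-1}{k}\Big/\binom{2n-1}{k}\leq C_0^j ,
\]
by Lemma~\ref{lem-ratio} and since $k\leq n$. Average over the insertions, and sum over the pairs and over $Y$. Each triple $(\wt M,Y,g)$ occurs at most $n_-$ times. Finally, $\sum_ga(R(g))\leq8\pi k$ by~\eqref{eq-area}.
\end{proof}

To bound $n_-$ we will encode trees by exploration. List the possible links out of the first vertex, then those out of each further vertex in order of discovery, and record which entries of the list are used. If the list has length at most $s$ and at most $q\leq s$ entries are used, then there are at most $(es/q)^q$ records.

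\subsection{Proof of Proposition~\ref{prop-tail}}

\begin{proof}[Proof of Proposition~\ref{prop-tail}]
We treat blocks first, and indicate the change for exchanged blocks at the end.

Given $M$ and a face $g$, consider the pairs $(B,H)$ with $H=H(B)$, $\deg H=t$ and $g\in H^2$. By~\eqref{eq-hull}, there are at most $Ct^2$ ways to locate a face of $H$ from $g$. There are then at most $2^{3t}$ choices for $H$, and at most $2^t$ choices for $B$. So
\begin{equation}\label{eq-crude}
\text{there are at most $Ct^2 16^t$ such pairs.}
\end{equation}
Since $\Osc(R)\leq Cs\,a(R)$, this proves the proposition for bounded $t$. From now on $t$ is large.

Let $B$ have $m$ faces and consist of $b$ chains. If $t<8L|H|$, then~\eqref{eq-hull} gives $|H\setminus B|\leq\delta|H|/2$, and hence
\begin{equation}\label{eq-thin}
|H\setminus B|\leq\delta m\qquad\text{and}\qquad 2m\leq t\leq16Lm .
\end{equation}
So the three cases below cover all blocks.

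\medskip
\noindent\underline{Case 1: Large faces, that is, $t\geq8L|H|$.} At most $t$ blocks have the same hull. So it suffices to apply Lemma~\ref{lem-count} with $X=H$, ranging over all possible hulls of this kind.

Cut the boundary of each face of $H$ into disjoint groups of $2L$ consecutive edges, discarding the remainder. There are at least $t/(2L)-|H|\geq t/(4L)$ groups. Fix $j=\lceil t/(4L)\rceil$ of them, and note that $|H|\leq j/2$. In each of these groups choose a road edge and a river edge, and insert the corresponding finger. The paths of the fingers are disjoint, so we can take $n_+=L^{2j}$.

The faces of $H$ are cut into $|H|+j\leq3j/2$ pieces, of total degree at most $t+8j\leq(4L+8)j$. Join the pieces into a tree, using the $j$ links across the fingers and $|H|-1$ links at old crossings. From a given piece, a link is specified by a corner and one of four options. Three options lead to the other faces at that crossing. The fourth says that this crossing and the next one along the river, moving away from the piece, form a finger.

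Given $\wt M$ and $g\in\wt S$, there are at most $Ct^2$ ways to locate a piece. The record of the tree then determines the fingers, and so it determines $M$, $H$ and the insertion. Hence we can take $n_-=Ct^2(100L)^{3j/2}$, and
\[
C_0^j\,n_-/n_+\leq Ct^2\bigl(1000\,C_0L^{-1/2}\bigr)^j .
\]
We fix $L$ so large that this is at most $Ct^2e^{-j}$.

\medskip
\noindent\underline{Case 2: Long chains, that is, \eqref{eq-thin} holds and $b\leq\delta m$.} Fix $m$; there are at most $t$ possible values. We apply Lemma~\ref{lem-count} with $X=B$, ranging over all subtrees of the face trees which are unions of chains and satisfy these conditions. This class does not depend on the coins.

The chains of $B$ have $m-b$ edges. Call such an edge a \textbf{site} unless it passes through $\infty$ or its lower face has degree two. There are at least $m-3b-1\geq m/2$ sites.

Let $e=(i,i+1)$ be a site, with upper face $f_+$ and lower face $f_-$. Then $e$ is the leftmost or the rightmost river edge of $f_-$, but not both. Suppose that it is the leftmost one; the other case is the mirror image. Insert a finger through $f_+$, from the upper arc at $i$ across $e$. The crossing $i$ becomes a zigzag $i_1<i_2<i_3$, with upper arc $(i_1,i_2)$ and lower arc $(i_2,i_3)$. In the face tree containing $B$, this has exactly two effects.
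\begin{itemize}
\item A new leaf, of degree two, is attached to $f_-$ across $(i_1,i_2)$. This edge is not a valley on either side.
\item The edge $(i_3,i+1)$, which now joins $f_+$ and $f_-$, is a valley of $f_-$. It is still not a valley of $f_+$.
\end{itemize}
So the chain is cut in two. One part ends at $f_+$, and the other ends with $f_-$ and the new leaf. Different sites have different endpoints, so we can do this at any $j=\lceil\theta m\rceil$ sites simultaneously. This gives $n_+\geq(m/(2j))^j\geq(4\theta)^{-j}$.

We now bound $n_-$, assuming $\delta\leq\theta$. Starting from $g$, we locate a face coming from $H$, in at most $Ct^2$ ways. We then record a path from it through $H\setminus B$ to a face coming from $B$. By~\eqref{eq-thin}, this uses at most $\delta m$ entries of a list of length $O(Lm)$.

Next, $B$ and the new leaves form a tree of $b+j\leq2j$ chains of $\wt M$, which we explore chain by chain. It has $b-1$ old links, which again use at most $\delta m$ entries of a list of length $O(Lm)$. Each of the $j$ new links is located at an end of both chains that it joins. Indeed, on one side it is the edge at which the chain stops, and on the other side it is the river edge next to the final leaf. So each chain has a bounded number of candidates for new links. Each new link determines its finger up to two choices.

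Altogether, for an absolute constant $C_1$ we can take
\[
n_-=Ct^2\,C_1^j\,(C_1L/\delta)^{2\delta m}.
\]
We fix $\theta$ so that $4\theta C_0C_1\leq e^{-2}$, and then $\delta$ so that $(C_1L/\delta)^{2\delta}\leq e^\theta$. This gives $C_0^jn_-/n_+\leq Ct^2e^{-j}$, with $j\geq\theta t/(16L)$.

\medskip
\noindent\underline{Case 3: Many branchings, that is, \eqref{eq-thin} holds and $b>\delta m$.} Fix $M$, $Y$ and a candidate $B$. Each of the $b-1$ links between its chains is a valley on some side. If $B$ is a block, then none of these valleys is selected. By (S2), each of $b-1$ disjoint pairs of coins then contains a rare coin. Call this event $E_B$, so that $\PP(E_B)\leq(2\ep)^{b-1}$.

Let $\wt\omega$ be obtained by resampling these coins. It has the same law as $\omega$ and is independent of $E_B$. By (S2), it gives a modification in $H$. So Lemma~\ref{lem-modif} and Proposition~\ref{prop-stable} show that
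\[
\E_\omega\bigl[\mathbf 1_{E_B}\Osc(R(H^2))\bigr]\leq Ct^3(2\ep)^{b-1}\sum_{g\in H^2}\E_\omega\bigl[a(R(g))\bigr].
\]
We sum over $B$ using~\eqref{eq-crude} and~\eqref{eq-area}. The total is at most $Ct^516^t(2\ep)^{\delta t/(16L)-1}k$. We fix $\ep$ so small that this decays exponentially in $t$.

\medskip
For exchanged blocks, Cases 1 and 2 are carried out in the exchanged picture. The insertions are still fingers through faces of $H$, so Lemma~\ref{lem-count} applies unchanged. In Case 3 the event $E_B$ depends on $\omega'$, which is independent of $\omega$, so no resampling is needed.
\end{proof}

\section{The permuton limits are one-dimensional}\label{sec-final}

We now combine Theorems~\ref{thm-ust} and~\ref{thm-cross} with Proposition~\ref{prop-energy}. We keep the setting of Section~\ref{sec-energy}, with $\ep$ fixed.

\subsection{Proof of Theorem~\ref{thm-box}}

The marks cut each of the two curves into $k+1$ arcs, which we call \textbf{gaps}. Let $Q(M,Y)$ be the number of pairs, consisting of a river gap and a road gap, which share an unmarked crossing.

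\begin{prop}\label{prop-gaps}
For $2\leq k\leq n$ we have $\E[Q(M,Y)]\leq Ck$.
\end{prop}
\begin{proof}
The family $\mcl F$ is determined by the skeleton and $Y$, and $Y$ is independent of $(M,\omega)$. Let $N(\Phi)$ be the crossing number of the road of $M$. By Theorems~\ref{thm-ust} and~\ref{thm-cross},
\[
\E\bigl[N(\Phi)^2\,\big|\,\text{skeleton},Y\bigr]\leq CK(\Phi)^{12}.
\]

Now condition on $(M,\omega,\omega',Y)$. Sample a new smoothing of $\mcl D'$ from the conditional law of the river given the exchanged skeleton. Let $\wh M$ be the resulting meander. This is a Gibbs resampling, so $(\wh M,Y)$ has the same law as $(M,Y)$. The meanders $M$ and $\wh M$ have the same crossings, in the same road order. Let $\wh N(\Phi)$ be the crossing number of the new river. Our conditioning fixes $\mcl F$ and the drawing of $\mcl D'$. So the same two theorems give
\[
\E\bigl[\wh N(\Phi)^2\,\big|\,M,\omega,\omega',Y\bigr]\leq CK'(\Phi)^{12}.
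\]

Consider a patch with functions $\Phi_1,\Phi_2$. Suppose that $q\geq2$ road gaps contain an unmarked crossing in the patch, and pick one such crossing in each gap. These crossings cut the road into $q$ arcs, and each arc contains a mark. At least $q-1$ of the arcs contain a mark at which $\Phi_1$ or $\Phi_2$ vanishes. So $q\leq1+N(\Phi_1)+N(\Phi_2)$. The same bound holds for the gaps of the new river, with $\wh N$ in place of $N$.

Every unmarked crossing lies in a patch. Multiplying the two bounds and summing over the patches, we get
\[
Q(\wh M,Y)\leq C\sum_{\Phi\in\mcl F}\bigl(1+N(\Phi)^2+\wh N(\Phi)^2\bigr).
\]
Take expectations and apply Proposition~\ref{prop-energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-box}]
Since $\Bx_\ell\leq2n$, we may assume that $\ell\geq4$. Put $k=\lceil4n/\ell\rceil$, so that $2\leq k\leq n$. Condition on $M$. Choose the parities of the indices $(i,j)$ so that at least a quarter of the occupied boxes have these parities, and pick one crossing in each such box.

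Call one of these boxes good if the preceding column of boxes and the preceding row of boxes each contain a mark. We impose no condition when the column or row does not exist. A given set of $\ell$ crossings misses $Y$ with probability at most $e^{-k\ell/(2n)}\leq e^{-2}$. So each box is good with probability at least $1/2$.

Two different good boxes differ by at least two in one index. So their crossings are separated by a mark in the corresponding linear order. The root is a mark, so if both crossings are unmarked, then they lie in different pairs of gaps. Hence
\[
\tfrac18\Bx_\ell(\sigma_n)\leq k+1+\E[Q(M,Y)\,|\,M],
\]
and Proposition~\ref{prop-gaps} concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-permuton}}

\begin{proof}[Proof of Theorem~\ref{thm-permuton}]
By the Skorokhod representation theorem, we may assume that $\perm_{\sigma_n}\to\perm$ almost surely along the subsequence. Let $\mcl N_m$ be the number of closed dyadic squares of side $2^{-m}$ which meet $\supp\perm$. The open $2^{-m}$-neighborhood of such a square has positive $\perm_{\sigma_n}$-mass for all large $n$. So, with $\ell_n=\lceil2^{-m}\cdot2n\rceil$, we have $\mcl N_m\leq C\liminf_n\Bx_{\ell_n}(\sigma_n)$. By Theorem~\ref{thm-box} and Fatou's lemma,
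\begin{equation}\label{eq-dyadic}
\E[\mcl N_m]\leq C2^m .
\end{equation}
Since $\mcl H^1(\supp\perm)\leq C\liminf_m2^{-m}\mcl N_m$, the expected length is finite.

By~\eqref{eq-dyadic} and the Borel--Cantelli lemma, almost surely $\mcl N_m\leq m^22^m$ for all large $m$. So the upper Minkowski dimension of the support is at most one. The support projects onto $[0,1]$, so its Hausdorff dimension is at least one. This proves the first assertion.

For the second assertion, let $\mcl N_m(t)$ count those of our squares which lie in the column containing $t$. The number of points of $\supp\perm$ on $\{t\}\times[0,1]$ is at most $\liminf_m\mcl N_m(t)$, and $\int_0^1\mcl N_m(t)\,dt=2^{-m}\mcl N_m$. By~\eqref{eq-dyadic} and Fatou's lemma, this number has a finite expected integral over $t$. The same argument applies to horizontal lines.
\end{proof}

\end{document}
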